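\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\def\EE{{\mathbb E}}\def\NN{{\mathbb N}}\def\PP{{\mathbb P}}
\def\RR{{\mathbb R}}\def\ZZ{{\mathbb Z}}
\def\cE{{\mathcal E}}\def\cF{{\mathcal F}}\def\cS{{\mathcal S}}\def\cU{{\mathcal U}}
\def\cMc{{\mathcal P_c(G)}}
\def\GL{\operatorname{GL}}\def\grass{\operatorname{Gr}}
\def\supp{\operatorname{supp}}\def\dist{\operatorname{dist}}
\def\diag{\operatorname{diag}}\def\Lip{\operatorname{Lip}}
\def\vep{\varepsilon}\def\one{{\mathbf 1}}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Optimal modulus of continuity of the Lyapunov exponents]
{Optimal modulus of continuity of the Lyapunov exponents of random matrix products}
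\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Lyapunov exponents of compactly supported random products in $\GL(d)$ have
modulus of continuity $1/\log(1/\Delta)$ at every point, where $\Delta$ is the
Wasserstein--Hausdorff distance, and that the largest exponent can drop by at most a power of
$\Delta$. Neither irreducibility nor simplicity is assumed. The modulus is optimal, and it cannot
be made locally uniform. In any dimension, the method also gives continuity of all the exponents
of Markov products, and of the largest exponent of fiber-bunched cocycles over one-sided shifts.
We show that over two-sided shifts the last statement is false for $d\ge5$.
\end{abstract}

\maketitle

\part{Lyapunov exponents and their dependence}

\section{Introduction}

\subsection*{Lyapunov exponents}
Let $g_0,g_1,\dots$ be independent matrices in $G=\GL(\RR^d)$ with a common compactly supported
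distribution $\nu$. By the theorems of Furstenberg, Kesten~\cite{FK60} and Oseledets~\cite{Ose68},
the singular values of $g_{n-1}\cdots g_0$ have almost sure exponential growth rates
$\lambda_1(\nu)\ge\cdots\ge\lambda_d(\nu)$, the \emph{Lyapunov exponents} of $\nu$.

Upper semicontinuity of $\lambda_1$ is a consequence of subadditivity. Lower semicontinuity is
delicate: Kifer~\cite{Kif82} showed that it may fail when the weight of a matrix tends to zero.
Furstenberg and Kifer~\cite{FK83} and Hennion~\cite{Hen84} obtained it at irreducible
distributions. Provided that the supports converge too, continuity holds at every distribution.
This is due to Bocker and Viana~\cite{BoV17} for $d=2$, and to Avila, Eskin and Viana~\cite{AEV}
in general.

\subsection*{Modulus of continuity theorem}
The theorem of \cite{AEV} gives no rate. We determine the best rate that is valid at every point.
For finitely many matrices the answer is the following.

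\begin{main}\label{thm:A}
Let $\nu=\sum_{i=1}^m p_i\delta_{A_i}$ with $A_i\in G$ and $p_i>0$. There is $C>0$ such that, for
small $\vep>0$, any probability measure $\nu'=\sum_{i=1}^m p'_i\delta_{A'_i}$ with
$\|A_i'-A_i\|+|p'_i-p_i|\le\vep$ for all $i$ satisfies
$$
|\lambda_j(\nu')-\lambda_j(\nu)|\le \frac{C}{\log(1/\vep)}\quad\text{for } 1\le j\le d .
$$
\end{main}

The closest earlier results are these. Le Page~\cite{LP89} proved H\"older continuity under strong
irreducibility and contraction. For $d=2$, Tall and Viana~\cite{TV20} proved a pointwise H\"older
estimate when $\lambda_1>\lambda_2$, and a pointwise log-H\"older estimate in general. The
extension of their results to all dimensions is proposed in \cite[Section~1]{AEV}. The H\"older
estimate for $\lambda_1$ when $\lambda_1>\lambda_2$ has been extended by Barreto, S\'anchez, Tall
and Viana~\cite{BSTV}, under an additional dimension hypothesis, and by Barrientos~\cite{Bar} in
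general. At the other extreme, Liu and Viana~\cite{LV} obtained a modulus $|\log\vep|^{-\gamma}$,
for some $\gamma>0$, at semisimple distributions with $\lambda_1=\lambda_d$. Our
Theorem~\ref{thm:B} has no hypothesis on the spectrum or on the invariant subspaces, and it
reaches the optimal exponent $\gamma=1$.

\subsection*{Exit times}
By \cite{FK83}, the only obstacle to lower semicontinuity is an invariant subspace on which the
growth rate is less than $\lambda_1$. Following \cite{AEV}, we call the largest such subspace $E$
the \emph{equator}. A perturbed trajectory rarely comes near $E$, but one must exclude that it
then stays for a very long time. Our main technical result, Theorem~\ref{thm:exit}, says that the
expected length of a stay is bounded, uniformly in the perturbation.

To prove it, we release a copy of the same subspace at each instant, and move all the copies by the
same matrices. The expected length of a stay equals the mean number of trapped copies. Two trapped
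copies produce a subspace of larger dimension, which escapes quickly, by induction. So the second
moment of the number of trapped copies is at most a constant times the first, and this bounds the
first. The idea of raising the dimension of a subspace near $E$ by adjoining a vector from a second
one comes from \cite{AEV}. The second moment argument takes the place of their Margulis functions
and couplings. We do not use their theorem, and so we obtain a short new proof of it.

\subsection*{Linear cocycles}
The argument needs little independence. In dimension $2$, continuity was proved by Malheiro and
Viana~\cite{MaV15} for Markov products (see Tall~\cite{Tall} for a modulus), and by Backes, Brown
and Butler~\cite{BBB18} for fiber-bunched H\"older cocycles. We extend the first of these theorems
to every dimension. We also extend the second one, for the largest exponent, when the base is a
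one-sided shift. Over two-sided shifts our proof requires a stronger bunching condition. Some
strengthening is necessary: Theorem~\ref{thm:D} shows that the theorem of \cite{BBB18} is false in
dimension $d\ge5$.

\subsection*{Further perspectives}
We leave three questions open. First, Theorem~\ref{thm:B} has no locally uniform version
(Example~\ref{ex:nonuniform}), but Theorem~\ref{thm:A} might have one. Second, for the intermediate
exponents of H\"older cocycles with $d\ge4$ we assume bunching of the exterior powers, and we do not
know whether this is needed. Third, over two-sided shifts we do not decide whether fiber-bunching
suffices for $d=3,4$, and for $d\ge5$ we only place the critical bunching exponent between $21/20$
and $3$.

\section{Statement of main results}

Let $\cMc$ be the set of compactly supported probability measures on $G$. Give $G$ the distance
$\|g-h\|+\|g^{-1}-h^{-1}\|$. Let $\Delta(\nu,\nu')$ be the sum of the $1$-Wasserstein distance
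between $\nu$ and $\nu'$ and the Hausdorff distance between their supports. It induces the
topology considered in \cite{AEV}.

\begin{main}\label{thm:B}
For every $\nu\in\cMc$ there are $C>0$ and $c\in(0,1)$ such that
$$
-C\Delta^c\le\sum_{i=1}^j\big(\lambda_i(\nu')-\lambda_i(\nu)\big)\le\frac{C}{\log(1/\Delta)}
$$
for every $1\le j\le d$ and every $\nu'\in\cMc$ with $0<\Delta=\Delta(\nu,\nu')<c$.
\end{main}

This contains Theorem~\ref{thm:A}. It suffices to prove it for $j=1$, because
$\lambda_1+\cdots+\lambda_j$ is the largest exponent of the $j$th exterior power, and
$g\mapsto\Lambda^jg$ is locally Lipschitz.

Next, let $\sigma:\Sigma\to\Sigma$ be a topologically mixing subshift of finite type, one-sided or
two-sided. Fix $\theta\in(0,1)$ and let $d_\theta(x,y)=\theta^{\min\{|i|:\,x_i\ne y_i\}}$. Any
H\"older function is Lipschitz for a suitable $\theta$. For $A:\Sigma\to G$ write
$A^n(x)=A(\sigma^{n-1}x)\cdots A(x)$, and let $\lambda_j(A,\mu)$ be the Lyapunov exponents relative
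to an invariant probability measure $\mu$. In particular,
$\lambda_1(A,\mu)=\inf_n\frac1n\int\log\|A^n\|\,d\mu$. A $d_\theta$-Lipschitz cocycle $A$ is
\emph{$b$-bunched} if
$$
\theta^N\sup_x\big(\|A^N(x)\|\,\|A^N(x)^{-1}\|\big)^b<1\quad\text{for some } N\ge1 .
$$
It is \emph{fiber-bunched} if this holds with $b=1$. A fully supported invariant probability
measure $\mu$ is \emph{quasi-Bernoulli} with constant $\Gamma_0$ if
$$
\Gamma_0^{-1}\mu[a]\,\mu[a']\le\mu[aa']\le\Gamma_0\,\mu[a]\,\mu[a']
\quad\text{for every admissible word } aa'.
$$
Such measures are ergodic. Equilibrium states of H\"older potentials are examples.

\begin{main}\label{thm:C}
Let $\mu_k\to\mu$ in the weak$^*$ topology, all these measures being quasi-Bernoulli with the same
constant. Let $A_k\to A$ uniformly, with bounded $d_\theta$-Lipschitz constants. Suppose that
\begin{itemize}
\item[(i)] $\Sigma$ is one-sided and $A$ is fiber-bunched, or
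\item[(ii)] $\Sigma$ is two-sided and $A$ is $3$-bunched.
\end{itemize}
Then $\lambda_1(A_k,\mu_k)\to\lambda_1(A,\mu)$.
\end{main}

Consequently, $\lambda_1+\cdots+\lambda_j$ converges whenever $\Lambda^jA$ satisfies the same
bunching condition. That is automatic for $j=d-1$ and $j=d$. For cocycles that depend on $x_0$ only,
$\theta$ may be taken arbitrarily small, and so we get:

\begin{corollary}
In any dimension, all the Lyapunov exponents of a product of invertible matrices driven by a
mixing finite Markov chain are continuous functions of the matrices and of the transition
probabilities, as long as the set of allowed transitions is kept fixed.
\end{corollary}

\begin{main}\label{thm:D}
Let $d\ge5$, $1\le b<21/20$, $\Sigma=\{0,1\}^\ZZ$ and $\theta=e^{-21/20}$. There are a fully
supported Bernoulli measure $\mu$, a $b$-bunched cocycle $A:\Sigma\to G$ depending only on $x_0$,
and cocycles $B_L\to A$ in the $d_\theta$-Lipschitz norm, such that
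$\limsup_L\lambda_1(B_L,\mu)<\lambda_1(A,\mu)$.
\end{main}

The exit time estimate is stated in Section~\ref{s:outline} and proved in
Section~\ref{s:induction}. Sections~\ref{s:potentials} and~\ref{s:modulus} contain the proof of
Theorem~\ref{thm:B} and the examples that show its optimality. Theorem~\ref{thm:C} is proved in
Section~\ref{s:cocycles}. Theorem~\ref{thm:D} is proved in Section~\ref{s:counter}, which can be
read on its own.

\part{Escaping from the equator}

\section{Outline of the proof}\label{s:outline}

\subsection{Fields of subspaces}
We treat two kinds of shift space $\Omega$ simultaneously.
\begin{itemize}
\item[(I)] $\Omega=(\supp\nu)^\NN$, with the measure $\nu^\NN$ and the cocycle $B(x)=x_0$.
Here we put $\ell=0$ and $D\equiv0$.
\item[(II)] $\Omega$ is a one-sided subshift of finite type, with a Lipschitz cocycle $B$.
Here we fix an integer $\ell\ge1$ and put $D=\theta^{-\ell}d_\theta$.
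\end{itemize}
Let $\cF_n$ be the $\sigma$-algebra generated by the first $n+\ell$ coordinates. The atoms of
$\cF_0$ are called \emph{cells}. They have $D$-diameter at most $1$, and $\sigma^n$ maps each atom
of $\cF_n$ bijectively onto a cell.

On the Grassmannian $\grass(r,d)$ we use the distance
$$
\sup\{\dist(v,F'): v\in F,\ |v|=1\}=\|\pi_F-\pi_{F'}\|,
$$
where $\pi_F$ is the orthogonal projection onto $F$. An \emph{$r$-field} is a $D$-Lipschitz map $F$
from a cell to $\grass(r,d)$. In case (I) this is just a subspace, and the reader may wish to keep
that case in mind. If $a$ is an atom of $\cF_n$ in the domain of $F$, then
$$
F_a(\sigma^nx)=B^n(x)F(x),\qquad x\in a,
$$
defines another field. Taking $a$ to be the atom of a random point, we call $F_a$ the \emph{image
of $F$ at time $n$}. It is $\cF_n$-measurable.

Fix $M\ge2$ and an orthogonal splitting $\RR^d=E\oplus W$ with $W\neq\{0\}$. Write $v=v_E+v_W$. The
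\emph{height} of a field is
$$
H(F)=\max_x\,\max\{|v_W|: v\in F(x),\ |v|=1\}.
$$
We say that $F$ is \emph{inside} if $H(F)\le1/3$, and \emph{outside} otherwise. The \emph{exit
time} $T_F$ is the first $n\ge0$ such that the image of $F$ at time $n$ is outside. We put $T_F=0$
off the domain of $F$. For $1\le r\le d$ define
$$
\rho_r=\frac{2^{1-r}}{8M^2},\qquad K_r=\frac{\rho_d}{100}\Big(\frac{\rho_d}{7}\Big)^{d-r},
$$
and let $\cS_r$ be the set of $K_r$-Lipschitz $r$-fields.

\subsection{Main inductive statement}
Consider a sequence of cocycles $B_k$ and invariant probability measures $\mu_k$. In case (I) the
space $\Omega$ depends on $k$ as well. Let $P_k:E\to E$ and $Q_k:W\to W$ be the diagonal blocks of
$B_k$. We assume that, for some constants $\Gamma\ge1$ and $\alpha<\beta$:
\begin{itemize}
\item[(H1)] Conditionally on any atom of $\cF_n$, the distribution of $\sigma^nx$ is at most
$\Gamma\mu_k$.
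\item[(H2)] $B_k$, $P_k\oplus Q_k$ and their inverses are bounded by $M$, and
$B_k-P_k\oplus Q_k\to0$ uniformly.
\item[(H3)] The images under $B_k$ of fields in $\cS_r$ belong to $\cS_r$.
\item[(H4)] With $w$ ranging over the $1$-Lipschitz fields of lines in $W$,
$$
\lim_{n}\limsup_{k}\sup_w\mu_k\big\{x:\|P_k^n(x)\|>e^{\alpha n}\text{ or }
\|Q_k^n(x)|_{w(x)}\|<e^{\beta n}\big\}=0 .
$$
\end{itemize}
Define $\tau_{r,k}=\sup\{\int T_F\,d\mu_k: F\in\cS_r,\ H(F)\ge\rho_r\}$.

\begin{theorem}\label{thm:exit}
Under (H1)--(H4), we have $\limsup_k\tau_{r,k}<\infty$ for every $r$, and
$\liminf_k\lambda_1(B_k,\mu_k)\ge\beta$.
\end{theorem}

If $r>\dim E$ then every $r$-field has height $1$, and so $\tau_{r,k}=0$. From there we proceed by
downward induction. A bound on $\tau_{r+1,k}$ implies that $(r+1)$-fields lose little time inside
(Lemma~\ref{l:cycles}). Then two $r$-fields of different heights cannot both stay inside for long
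(Lemma~\ref{l:pairs}). The second moment method converts this into a bound on $\tau_{r,k}$.

\section{The induction}\label{s:induction}

Throughout this section $k$ is large, and we often omit it from the notation. Note that (H1) also
holds at stopping times.

\subsection{Good blocks}
Let $F\in\cS_r$ have $H(F)\ge\rho_d$. Choose a point $x_*$ and a unit vector $z_*\in F(x_*)$ that
realize the height. We call $z(x)=\pi_{F(x)}z_*$ the \emph{test vector} of $F$. It is
$K_r$-Lipschitz, and $K_r\le\rho_d/100$. Hence
\begin{equation}\label{eq:test}
|z(x)|\le1,\qquad |z(x)_W|\ge0.99\,H(F),
\end{equation}
and the line field $\RR z_W$ is $1$-Lipschitz. If $F$ is outside then \eqref{eq:test} and (H2) give
$|(Bz)_W|\ge1/(8M)$ and $|Bz|\le M$. Thus
\begin{equation}\label{eq:entrance}
\text{the image at time $1$ of an outside field in $\cS_r$ has height at least $\rho_1$.}
\end{equation}

Call a point $x$ in the domain of $F$ \emph{$n$-good} for $F$ if
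\begin{equation}\label{eq:good}
\begin{gathered}
|(B^n(x)y)_E|\le2e^{\alpha n}|y|\quad\text{for all } y\in\RR^d,\\
|(B^n(x)z(x))_W|\ge\max\{\tfrac14\rho_de^{\beta n},\,2e^{\alpha n}\}.
\end{gathered}
\end{equation}
In that case $|B^nz|\le\frac32|(B^nz)_W|$, and so the image of $F$ at time $n$ is outside. Let
$\epsilon_{n,k}$ be the supremum, over all such $r$ and $F$, of the measure of the set of points in
the domain of $F$ that are not $n$-good. For fixed $n$ and large $k$, (H2) gives
$\|B^n-P^n\oplus Q^n\|\le e^{\alpha n}$. So (H4), applied to $\RR z_W$, yields
\begin{equation}\label{eq:eps}
\lim_n\limsup_k\epsilon_{n,k}=0 .
\end{equation}

\subsection{Cycles}
Let $N\ge1$ and let $F\in\cS_r$ have $H(F)\ge\rho_r$. Put $s_0=T_F$, and let $s_{j+1}$ be the first
time $\ge s_j+N$ at which the image of $F$ is outside. The block $[s_j,s_j+N]$ is \emph{good} if
$\sigma^{s_j}x$ is $N$-good for the image at time $s_j$. The \emph{lost time} of the $j$th cycle is
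$$
\xi_j=(s_{j+1}-s_j-N)+N\,\one\{[s_j,s_j+N]\text{ is not good}\}.
$$

\begin{lemma}\label{l:cycles}
Suppose that $\limsup_k\tau_{r,k}<\infty$, and let $\vep>0$. If $N$ is large, and $k$ is large
depending on $N$, then $\EE(\xi_j\mid\cF_{s_j})\le\vep N$ for every such $F$ and every $j$.
\end{lemma}

\begin{proof}
If $s_{j+1}>s_j+N$, there is $1\le n\le N$ such that the image is outside at time $s_j+n-1$ and
inside from time $s_j+n$ to time $s_{j+1}-1$. For each $n$, the conditional probability that the
image enters at time $s_j+n$ is at most $\Gamma\epsilon_{n,k}$. By \eqref{eq:entrance} and (H1),
the stay that follows has conditional expected length at most $\Gamma\tau_{r,k}$. Therefore
$$
\EE(\xi_j\mid\cF_{s_j})\le\Gamma^2\tau_{r,k}\sum_{n=1}^N\epsilon_{n,k}+N\Gamma\epsilon_{N,k},
$$
and the claim follows from \eqref{eq:eps}.
\end{proof}

\subsection{Pairs of fields}

\begin{lemma}\label{l:pairs}
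Let $r<d$ and suppose that $\limsup_k\tau_{r+1,k}<\infty$. There is $C_0$ such that, for large $k$,
$$
\int\min\{T_F,T_{F'}\}\,d\mu_k\le C_0
$$
whenever $F,F'\in\cS_r$ satisfy $H(F)\ge\rho_r$ and $H(F')\le\rho_{r+1}$.
\end{lemma}

\begin{proof}
We may assume that the two fields have the same domain, for otherwise the integrand vanishes. Let
$v$ be the test vector of $F$. For any vector $y$,
\begin{equation}\label{eq:dist}
\dist(y,F'(x))\ge|y_W|-H(F')\,|y| .
\end{equation}
Thus $\dist(v,F')\ge\rho_r/3$ everywhere. Let $\hat F=F'\oplus\RR v$. A unit vector in $\hat F(x)$
has the form $f+tv(x)$ with $f\in F'(x)$, $|t|\le3/\rho_r$ and $|f|\le1+3/\rho_r$. So $\hat F$ is
$(7K_r/\rho_r)$-Lipschitz. Hence $\hat F\in\cS_{r+1}$, and $H(\hat F)\ge\rho_{r+1}$ by
\eqref{eq:test}. We use the cycles $s_j$, $\xi_j$ of $\hat F$.

Put $T=\min\{T_F,T_{F'}\}$ and
$$
X_n=\log\frac{\dist(B^nv,B^nF')}{|B^nv|}.
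$$
Then $X_n\le0$, $X_0\ge\log(\rho_r/3)$ and $|X_{n+1}-X_n|\le2\log M$.

Suppose that the block $[s_j,s_j+N]$ is good and $s_j+N<T$. Let $g$ be the product of the matrices
in this block, and let $z$ be the value at $\sigma^{s_j}x$ of the test vector of the image of
$\hat F$. Since $\hat F/F'$ is a line, over this block the numerator in $X_n$ is multiplied by
$$
\frac{\dist(gz,B^{s_j+N}F')}{\dist(z,B^{s_j}F')}
\ge|(gz)_W|-\tfrac13|gz|\ge\tfrac12|(gz)_W|\ge\tfrac18\rho_de^{\beta N}.
$$
Here we used \eqref{eq:good}, and \eqref{eq:dist} for the image of $F'$, which is inside. The image
of $F$ is inside as well, and so
$$
|B^{s_j+N}v|\le2|(B^{s_j+N}v)_E|\le4e^{\alpha N}|B^{s_j}v| .
$$
For large $N$ it follows that $X_{s_j+N}-X_{s_j}\ge c_1N$, where $c_1=(\beta-\alpha)/2$. Setting
$C_1=c_1+2\log M$, we conclude that, whether or not the block is good,
$$
X_{s_{j+1}}-X_{s_j}\ge c_1N-C_1\xi_j\quad\text{whenever } s_{j+1}<T .
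$$

Fix $N$ large enough for Lemma~\ref{l:cycles} to hold with $\vep=c_1/(2C_1)$. For $J_0\in\NN$, let
$J$ be the number of $j<J_0$ with $s_j<T$. Adding the previous inequalities over $j<J-1$, and using
$X_n\le0$, we get
$$
c_1N(J-1)\le\log(3/\rho_r)+C_1s_0+C_1\sum_{j<J}\xi_j .
$$
The event $\{j<J\}$ belongs to $\cF_{s_j}$, and so
$\int\sum_{j<J}\xi_j\,d\mu\le\vep N\int J\,d\mu$. Hence
$$
\tfrac12c_1N\int J\,d\mu\le c_1N+\log(3/\rho_r)+C_1\tau_{r+1,k}.
$$
Now let $J_0\to\infty$. Then $T\le s_J\le s_0+\sum_{j<J}(N+\xi_j)$, and therefore
$\int T\,d\mu\le\tau_{r+1,k}+2N\int J\,d\mu$. This is bounded independently of $k$, $F$ and $F'$.
\end{proof}

\subsection{The second moment}
Let $r<d$, and assume that $\limsup_k\tau_{r+1,k}<\infty$. Take $F\in\cS_r$ with
$H(F)\ge\rho_r$, and write $T=T_F$. For $n\ge1$ define
$$
t_n=\int\min\{T,n\}\,d\mu,\qquad Z=\sum_{j=0}^{n-1}\one\{T\circ\sigma^j\ge n-j\}.
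$$
Since $\mu$ is invariant, $\int Z\,d\mu=t_n$. Expand $Z^2$ and group the pairs of indices $i<j$
according to $m=j-i$. Using invariance again, we get
\begin{equation}\label{eq:second}
t_n^2\le\int Z^2d\mu\le t_n+2\sum_{m=1}^{n-1}\int_{\{T>m\}}\min\{T-m,\,T\circ\sigma^m,\,n\}\,d\mu .
\end{equation}
On an atom $a\subset\{T>m\}$ of $\cF_m$ we have $T-m=T_{F_a}\circ\sigma^m$. By (H1), the conditional
expectation of the last integrand on $a$ is at most $\Gamma\int\min\{T_{F_a},T_F,n\}\,d\mu$. This
is at most $\Gamma C_0$ if $H(F_a)\le\rho_{r+1}$, by Lemma~\ref{l:pairs}, and it is at most
$\Gamma t_n$ in any case.

Let $V$ be the expected number of times $m<T$ at which the image of $F$ has height greater than
$\rho_{r+1}$. By \eqref{eq:eps}, there is $N'$ such that $\Gamma\epsilon_{N',k}\le1/2$ for large
$k$. At each such time $m$, the conditional probability of $T\le m+N'$ is at least $1/2$. There are
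at most $N'$ integers $m$ with $m<T\le m+N'$, and so $V\le2N'$. Since
$\sum_{m<n}\mu(T>m)=t_n$, the inequality \eqref{eq:second} becomes
$$
t_n^2\le(1+2\Gamma C_0+4\Gamma N')\,t_n .
$$
Letting $n\to\infty$, we find that $\tau_{r,k}\le1+2\Gamma C_0+4\Gamma N'$. This completes the
induction.

\subsection{Conclusion}
Let $v\in W$ be a unit vector. Apply Lemma~\ref{l:cycles} to the constant field $\RR v$ on each
cell, so that $s_0=0$. Over a good block, $|B^nv|$ is multiplied by at least $e^{\beta'N}$, where
$\beta'=\beta+N^{-1}\log(\rho_d/4)$. The good blocks contained in $[0,n]$ cover all of it, except for
a length of at most $N+\sum_{j\le n/N}\xi_j$. Hence
$$
\int\log|B^nv|\,d\mu\ge\beta'n-(|\beta'|+\log M)\big(N+\vep(n+N)\big).
$$
Thus $\liminf_k\lambda_1(B_k,\mu_k)\ge\beta'-(|\beta'|+\log M)\vep$. Letting $N\to\infty$ and then
$\vep\to0$ completes the proof of Theorem~\ref{thm:exit}. \qed

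\part{Random products}

\section{Invariant subspaces}\label{s:potentials}

In this section and the next, $C$ and $c$ denote positive constants that depend only on $\nu$ and
may change from line to line. We write $\lambda=\lambda_1(\nu)$, and $S_n=g_{n-1}\cdots g_0$ is the
random product associated with $\nu$.

\subsection{Reduction to the semisimple case}
Choose a maximal flag of subspaces invariant under $\supp\nu$. It defines an orthogonal
decomposition $\RR^d=V_1\oplus\cdots\oplus V_m$ in which $\supp\nu$ is block upper triangular, with
irreducible diagonal blocks. Let $\nu_0$ be the distribution of the block diagonal part. The
largest exponent of a block triangular product is the maximum of those of its diagonal blocks
\cite[Lemma~3.6]{FK83}, and so $\lambda_1(\nu_0)=\lambda$.

For $0<t<1$, let $h_t$ act on $V_i$ as multiplication by $t^{-i}$. Conjugation by $h_t$ moves each
element of $\supp\nu$ to within $Ct$ of its block diagonal part. It expands distances by at most
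$t^{1-d}$, and it preserves Lyapunov exponents. With $t=\Delta(\nu,\nu')^{1/d}$ we get
$$
\Delta(\nu_0,h_t\nu'h_t^{-1})\le C\Delta(\nu,\nu')^{1/d}.
$$
Hence it suffices to prove Theorem~\ref{thm:B} when $\nu=\nu_0$, and we assume this from now on.

Let $W$ be the sum of the blocks $V_i$ with largest exponent $\lambda$, and let $E$ be the sum of
the others. Let $M\ge2$ bound $\|g^{\pm1}\|$ on a neighborhood of $\supp\nu$.

\subsection{Potentials}
In each $V_i$, choose a proper subspace that is maximal among those with finite orbit under the
group generated by $\supp\nu$. Let $\cU$ be the finite set of all quotients $U=V_i/K$, where
$1\le i\le m$ and $K$ is in the orbit of the chosen subspace. Each $g\in\supp\nu$ permutes $\cU$
and induces isomorphisms $U\to gU$. Let $v_U\in U$ be the image of the $V_i$-component of a vector
$v$, and let $\chi_U$ be the largest exponent on $V_i$. By irreducibility, the subspaces $K$ in an
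orbit have trivial intersection. Thus
\begin{equation}\label{eq:norms}
c|v|\le\max_{U\in\cU}|v_U|\le|v| .
\end{equation}

The next lemma solves a Poisson equation of the type used by Le Page~\cite{LP89} and by Benoist
and Quint~\cite{BQ16}. Subspaces with finite orbit play a related role in \cite{LV}. Since we do
not assume contraction, we include a proof. It relies on the following classical fact
\cite[Chapter~III, Proposition~3.2]{BL85}. Let $h_1,h_2,\dots$ be independent identically
distributed invertible matrices whose support preserves no finite union of proper non-zero
subspaces. Then, for every $v\ne0$,
\begin{equation}\label{eq:BL}
\sup_n\frac{\|h_n\cdots h_1\|}{|h_n\cdots h_1v|}<\infty\quad\text{almost surely.}
\end{equation}

\begin{lemma}\label{l:potential}
There are $\gamma\in(0,1]$ and $\gamma$-H\"older functions $\phi_U$ on the projective spaces of the
$U\in\cU$ such that $\psi_U(v)=\log|v|+\phi_U(\RR v)$ satisfies
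$$
\int\psi_{gU}(gv)\,d\nu(g)=\psi_U(v)+\chi_U\quad\text{for all } v\in U\setminus\{0\}.
$$
\end{lemma}

\begin{proof}
We work within one orbit in $\cU$. On it, $S_nU$ is an irreducible finite Markov chain. The
products between consecutive returns to $U$ induce independent identically distributed elements of
$\GL(U)$, and we claim that \eqref{eq:BL} applies to them. Otherwise, some proper non-zero subspace
of $U$ has finite orbit under the products of elements of $\supp\nu$ that fix $U$. Any product can
be completed to one that fixes $U$, by multiplying it on the left by one of finitely many others.
So the subspace has finite orbit under all products, and hence under the group. This contradicts
the maximality of $K$.

For a unit vector $v\in U$, let $Y_n(v)=\log(\|S_n|_U\|/|S_nv|)$ and $Y(v)=\sup_nY_n(v)$. By
\eqref{eq:BL}, $Y_n(v)$ is almost surely bounded along the return times. Its increments are at most
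$2\log M$ in absolute value. Moreover, after the first time that $Y_n(v)$ exceeds a given level,
the chain returns to $U$ within $\#\cU$ steps with probability at least $c$. It follows that
$Y(v)<\infty$ almost surely.

If $Y(v)\le R$ and $|v'-v|\le e^{-R}/2$, then $Y(v')\le R+\log2$. So, by compactness, there is $R$
such that $\PP(Y(v)>R)\le1/2$ for all $U$ and $v$. Restart the walk at the first time that $Y_n(v)$
exceeds $R$, and use submultiplicativity of the norm. By induction, this gives
$\PP(Y(v)>j(R+2\log M))\le2^{-j}$. Hence $\EE\,e^{\gamma Y(v)}\le C$ for some $\gamma\in(0,1]$.

Let $f_n(v)=\EE\log(|S_nv|/|v|)$. For unit vectors $v,v'\in U$,
$$
f_n(v')-f_n(v)\le\EE\log\big(1+e^{Y(v)}|v-v'|\big)\le C|v-v'|^\gamma .
$$
If $T$ is the time at which the chain hits another element $U'$ of the orbit, then the strong
Markov property gives $|f_n(v)-\EE f_n(S_Tv)|\le2\,\EE T\log M$. So the oscillation of $f_n$ on the
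union of the projective spaces in the orbit is bounded independently of $n$. The integral of $f_n$
against a fixed stationary measure on this union equals $n\chi$, for some $\chi$. Thus the functions
$f_n-n\chi$ are uniformly bounded and uniformly $\gamma$-H\"older. Let $(\phi_U)$ be a uniform limit
point of their Ces\`aro averages. The identity
$$
f_{n+1}(v)=\int\Big(\log\frac{|gv|}{|v|}+f_n(gv)\Big)\,d\nu(g)
$$
gives the equation in the lemma, with $\chi$ in place of $\chi_U$. Then $\psi_{S_nU}(S_nv)-n\chi$ is
a martingale with bounded increments. By \eqref{eq:norms}, every non-zero vector in the block $V_i$
grows almost surely at the rate $\chi$. Therefore $\chi=\chi_U$.
\end{proof}

Fix $\alpha<\beta<\lambda$, with $\alpha$ greater than all the exponents on $E$. The
Azuma--Hoeffding inequality for these martingales, together with \eqref{eq:norms}, gives
\begin{equation}\label{eq:LD}
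\PP\big(\|S_n|_E\|\ge e^{\alpha n}\text{ or }|S_nw|\le e^{\beta n}\big)\le Ce^{-cn}
\quad\text{for every unit vector } w\in W.
\end{equation}

\section{The modulus of continuity}\label{s:modulus}

Let $\Delta=\Delta(\nu,\nu')$ be small, and let $S'_n$ be the random product associated with $\nu'$.

\subsection{The upper bound}
We combine the potentials by means of the standard regularized maximum. Let $(\zeta_U)_{U\in\cU}$
be independent, with a common smooth density supported in $[-1,1]$. Define
$\Phi(y)=\EE\max_U(y_U+\zeta_U)$. This function is symmetric and smooth on $\RR^\cU$, its gradient
is a probability vector, and its second derivatives are bounded. It does not depend on the
coordinates that are below $\max y-2$, and we allow those to be $-\infty$. For $L\ge1$ put
$$
\Psi(v)=L\,\Phi\big((\psi_U(v_U)/L)_{U\in\cU}\big).
$$
Then $\Psi(v)-\log|v|$ depends only on $\RR v$. For unit vectors, \eqref{eq:norms} shows that
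$\Psi$ does not change if each $\psi_U$ is replaced with $\max\{\psi_U,-2L-C\}$. Since $\exp\psi_U$
is $\gamma$-H\"older on the unit ball of $U$, it follows that $\Psi$ is $\gamma$-H\"older on the
unit sphere, with constant $Ce^{2L}$.

Suppose that all the $v_U$ are non-zero. For $g\in\supp\nu$, the increments
$\psi_{gU}(gv_U)-\psi_U(v_U)$ are bounded, and their means are $\chi_U\le\lambda$. By the symmetry
of $\Phi$ and Taylor's formula,
$$
\int\Psi(gv)\,d\nu(g)\le\Psi(v)+\lambda+C/L .
$$
By continuity, this holds for all $v\neq0$. Replacing $\nu$ with $\nu'$ changes the integral by at
most $Ce^{2L}\Delta^\gamma$. By Furstenberg's formula \cite[Proposition~6.7]{LLE}, there is a
$\nu'$-stationary measure on the projective space for which the mean of $\log(|gv|/|v|)$ is
$\lambda_1(\nu')$. By stationarity, $\Psi(gv)-\Psi(v)$ has the same mean. Therefore
$$
\lambda_1(\nu')\le\lambda+C/L+Ce^{2L}\Delta^\gamma .
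$$
The choice $L=(\gamma/4)\log(1/\Delta)$ gives the upper bound in Theorem~\ref{thm:B}.

\subsection{The lower bound}
Any sequence $\nu_k\to\nu$ in $\cMc$ satisfies (H1)--(H4), in case (I), for large $k$. Indeed, (H1)
and (H3) are trivial, and (H2) follows from the convergence of the supports. Condition (H4) follows
from \eqref{eq:LD}, weak$^*$ convergence, and compactness of the unit sphere of $W$. So
Theorem~\ref{thm:exit} provides a constant $\tau$ such that, for all $\nu'$ near $\nu$, every line
of height at least $\rho_1$ has expected exit time at most $\tau$.

Let $N=\lfloor c_0\log(1/\Delta)\rfloor$, where $c_0>0$ is a small constant. We claim that there is
$p\le C\Delta^c$ such that
\begin{equation}\label{eq:rare}
\PP(\RR S'_nv\text{ is inside})\le p
\quad\text{whenever $\RR v$ is outside and } N\le n\le2N .
\end{equation}
Couple the factors of $S_n$ and $S'_n$ optimally. With probability at least $1-2N\sqrt\Delta$, the
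first $2N$ factors differ by at most $\sqrt\Delta$. In that case
$\|S'_n-S_n\|\le2NM^{2N}\sqrt\Delta\le e^{\alpha n}$, if $c_0$ is small enough. Take $|v|=1$. Off
the event in \eqref{eq:LD}, with $w=v_W/|v_W|$, we then have
$$
|(S'_nv)_E|\le2e^{\alpha n}\le\tfrac13e^{\beta n}-e^{\alpha n}\le|(S'_nv)_W| .
$$
This proves \eqref{eq:rare}.

Now start from a unit vector $v\in W$. Call $t$ an \emph{entrance} if the line is outside at time
$t-1$ and inside at time $t$. An entrance $t\ge2N$ is of one of two kinds.
\begin{itemize}
\item The line is outside at some time in $[t-2N,t-N]$. By \eqref{eq:rare}, an entrance of this
kind occurs at a given $t$ with probability at most $(N+1)p$.
\item The line is inside throughout $[t-2N,t-N]$. Then $t$ comes less than $N$ steps after the end
of a stay of length greater than $N$. By \eqref{eq:rare}, such a stay begins at a given time with
probability at most $p$.
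\end{itemize}
So the expected number of entrances up to time $n$ is at most $2N+(2N+1)pn$. By
\eqref{eq:entrance} and the Markov property,
\begin{equation}\label{eq:occupation}
\limsup_n\frac1n\sum_{t<n}\PP(\RR S'_tv\text{ is inside})\le\tau(2N+1)p\le C\Delta^c .
\end{equation}

Finally, let $\Psi_0(y)$ be the maximum of $\log|y|-C_2$ and of the $\psi_U(y_U)$ with
$\chi_U=\lambda$. By \eqref{eq:norms}, we may choose $C_2$ so that the maximum is attained by one
of the $\psi_U$ whenever $\RR y$ is outside. For such $y$, Lemma~\ref{l:potential} gives
$\int\Psi_0(gy)\,d\nu(g)\ge\Psi_0(y)+\lambda$. The function $\Psi_0(y)-\log|y|$ is
$\gamma$-H\"older on the projective space. So, for every $y\ne0$,
$$
\int\Psi_0(gy)\,d\nu'(g)\ge\Psi_0(y)+\lambda-C\Delta^\gamma-C\,\one\{\RR y\text{ is inside}\}.
$$
Summing along the trajectory $S'_tv$ and using \eqref{eq:occupation}, we obtain
$\lambda_1(\nu')\ge\lambda-C\Delta^c$. The proof of Theorem~\ref{thm:B} is complete. \qed

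\subsection{Optimality}
Let $I_{ij}$ denote the elementary matrix that maps $e_j$ to $e_i$. The logarithmic singularity in
the first example is known from the study of the random field Ising chain \cite{DH83,GG22}.

\begin{example}\label{ex:sharp}
Let $d\ge2$, and let $\nu$ give equal weights to $\diag(e,e^{-1},1,\dots,1)$ and its inverse. Then
$\lambda_1(\nu)=0$. Let $\nu_\vep$ be obtained by adding $\vep(I_{12}+I_{21})$ to both matrices, so
that $\Delta(\nu,\nu_\vep)\le C\vep$. All the entries are non-negative. In each stretch of $n+1$
factors, use the first one to move to whichever of $e_1$, $e_2$ is expanded more by the other $n$.
If $Z_n$ denotes the simple random walk, this shows that
$$
\lambda_1(\nu_\vep)\ge\frac{\EE|Z_n|+\log\vep}{n+1}\ge\frac{\sqrt{n/3}+\log\vep}{n+1}.
$$
Taking $n=\lceil12\log^2\vep\rceil$, we get $\lambda_1(\nu_\vep)\ge1/(13\log(1/\vep))$ for small
$\vep$. So the modulus in Theorems~\ref{thm:A} and~\ref{thm:B} cannot be improved.
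\end{example}

The second example is a variation on Kifer's~\cite{Kif82}.

\begin{example}\label{ex:nonuniform}
For $t>1$ let
$$
a=\begin{pmatrix}t&1\\0&1/t\end{pmatrix},\qquad g=\begin{pmatrix}1&1\\1/t-t&1\end{pmatrix}.
$$
As $t\to1$, both converge to the same unipotent matrix $u$. Fix $t$, and pass to a basis in which
$a=\diag(t,1/t)$. In that basis $g_{11}=0$, and so $\|a^mga^n\|\le Ct^{|m-n|}$. Let
$\nu_p=(1-p)\delta_a+p\delta_g$. Cut the product into words $ga^mga^n$, where $m$ and $n$ are
independent geometric variables. These words have mean length $2/p$, and $\EE|m-n|\le1/p$. Hence
$\lambda_1(\nu_p)\le\frac12\log t+Cp$.

Let $\nu'_p$ be obtained by replacing $g$ with $g+\zeta I_{11}$, where $\zeta$ is uniform in
$[-p,p]$. The $(1,1)$ entry of the product is affine in each of the variables $\zeta$, and the
coefficient of the product of all of them is $t$ raised to the number of factors $a$. Since
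$\EE\log|\zeta+s|\ge\log p-1$ for every real $s$, we get
$\lambda_1(\nu'_p)\ge(1-p)\log t+p(\log p-1)$. However, $\Delta(\nu_p,\nu'_p)\to0$ as $p\to0$. Thus
$\lambda_1$ is not uniformly continuous on any neighborhood of $\delta_u$.
\end{example}

\part{Fiber-bunched cocycles}

\section{Continuity}\label{s:cocycles}

We prove Theorem~\ref{thm:C}, beginning with case (i). Since $\lambda_1$ is an infimum of
continuous functions, we only need the lower bound. Passing to an iterate, we may assume that
$\theta\sup_x\|A(x)\|\|A(x)^{-1}\|<1$. After increasing $\theta$ slightly, we may also assume that
$A_k\to A$ in the Lipschitz norm.

A matrix $g$ acts on each Grassmannian with Lipschitz constant $\|g\|\|g^{-1}\|$. So, if a cocycle
$B$ satisfies $\|B\|\|B^{-1}\|\le\kappa<1/\theta$ and $\|B^{-1}\|\le M$, then the image at time $1$
of a $K$-Lipschitz field has Lipschitz constant at most
\begin{equation}\label{eq:LY}
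\kappa\theta K+M\theta^{\ell}\Lip_{d_\theta}(B).
\end{equation}

\subsection{The equator}
Let $\lambda=\lambda_1(A,\mu)$ and
$$
S(x)=\big\{v:\limsup_n\tfrac1n\log|A^n(x)v|<\lambda\big\}.
$$
By the Oseledets theorem, there is $\lambda'<\lambda$ with the following properties for almost
every $x$. The subspace $S(x)$ is proper, and $\|A^n(x)|_{S(x)}\|$ grows at a rate at most
$\lambda'$. All the singular values of the induced map $\RR^d/S(x)\to\RR^d/S(\sigma^nx)$ grow at the
rate $\lambda$.

Let $\cE$ be the space of Lipschitz maps $v:\Sigma\to\RR^d$ with $v(x)\in S(x)$ almost everywhere,
and let $E(x)=\{v(x):v\in\cE\}$. If $v\in\cE$, then $x\mapsto A(x)^{-1}v(\sigma x)$ is in $\cE$. By
the quasi-Bernoulli property, so is $x\mapsto A(ix)v(ix)$ for each symbol $i$, where we set it to
zero if $ix$ is not admissible. Thus $A(x)E(x)=E(\sigma x)$ for every $x$. The set where
$\dim E(x)$ is maximal is open and forward invariant, and so it is the whole of $\Sigma$. It follows
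that $E(x)$ is locally spanned by finitely many elements of $\cE$. Hence it is a Lipschitz bundle,
contained in $S(x)$ almost everywhere.

The Gram--Schmidt process on small cylinders gives a Lipschitz family of orthogonal maps that send
$E(x)$ to a fixed subspace $E$. We conjugate $A$ and the $A_k$ by it. With $W=E^\perp$, we then have
$$
A=\begin{pmatrix}P&R\\0&Q\end{pmatrix},\qquad
A_k=\begin{pmatrix}P_k&R_k\\R'_k&Q_k\end{pmatrix},
$$
and $R'_k\to0$ in the Lipschitz norm. If $t_k\to0$ slowly enough, then
$$
B_k=\begin{pmatrix}P_k&t_kR_k\\t_k^{-1}R'_k&Q_k\end{pmatrix}
$$
converges to $P\oplus Q$ in the Lipschitz norm. It is conjugate to $A_k$, so it has the same
exponents. The norms of $P\oplus Q$ and of its inverse do not exceed those of $A$ and $A^{-1}$. Thus
(H2) holds for some $M$, and \eqref{eq:LY} gives (H3) for large $k$, once $\ell$ is fixed large
enough.

Conditionally on an atom of $\cF_n$, the distribution of $\sigma^nx$ is within a factor
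$\Gamma_0^2$ of the normalized restriction of the measure to a cell. The measures of the cells are
bounded below, because $\mu_k\to\mu$. This gives (H1).

\subsection{Uniform growth in the quotient}

\begin{lemma}\label{l:transverse}
Every field $w$ of lines in $W$ satisfies $w(x)\not\subset S(x)$ almost everywhere.
\end{lemma}

\begin{proof}
Suppose that $Z=\{w\subset S\}$ has positive measure. By the martingale convergence theorem, there
are atoms $a_n$ of $\cF_n$ with $\mu(Z\mid a_n)\to1$. Let $w_n$ be the image of $w$ along $a_n$
under the cocycle $Q$. Since $E\subset S$ almost everywhere, $\mu\{w_n\not\subset S\}\to0$. By
\eqref{eq:LY}, the $w_n$ are uniformly Lipschitz. So a subsequence is defined on a common cell and
converges uniformly to a field $w_\infty$. This field lies in $W$, and almost everywhere in $S$. A
non-vanishing Lipschitz section of $w_\infty$ over a small cylinder, extended by zero, belongs to
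$\cE$. That contradicts the definition of $E$.
\end{proof}

The set of $1$-Lipschitz line fields in $W$ is compact. So Lemma~\ref{l:transverse} implies that
$\sup_w\mu\{\angle(w,S)\le t\}\to0$ as $t\to0$. For $v\in W$ we have
$|Q^nv|\ge\dist(A^nv,S(\sigma^nx))$ almost everywhere. Hence, for any
$\lambda'<\alpha<\beta<\lambda$,
$$
\lim_n\sup_w\mu\big\{\|P^n\|\ge e^{\alpha n}\text{ or }\|Q^n|_w\|\le e^{\beta n}\big\}=0 .
$$
Now (H4) follows, by the same compactness and the convergence of $\mu_k$, $P_k$ and $Q_k$.
Theorem~\ref{thm:exit} gives $\liminf_k\lambda_1(A_k,\mu_k)\ge\beta$. Since $\beta<\lambda$ is
arbitrary, case (i) is proved.

\subsection{Two-sided shifts}
We reduce case (ii) to case (i) by the usual conjugation along stable holonomies (see
\cite{BV04}), keeping track of the loss of regularity. Passing to an iterate, we may assume that
$\|A\|\|A^{-1}\|<\kappa$ everywhere, where $\kappa^3\theta<1$. For any $x$ and $y$, the matrix
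$A^n(x)^{-1}A^n(y)$ is the product, for $j=n-1,\dots,0$, of the factors
\begin{equation}\label{eq:factors}
A^j(x)^{-1}A(\sigma^jx)^{-1}A(\sigma^jy)A^j(x)
=\mathrm{id}+O\big(\kappa^jd_\theta(\sigma^jx,\sigma^jy)\big).
\end{equation}
Let $x^*$ be obtained from $x$ by replacing its negative coordinates with an admissible past that
depends only on $x_0$. By \eqref{eq:factors}, $h_n(x)=A^n(x^*)^{-1}A^n(x)$ converges to a continuous
function $h:\Sigma\to G$, with error $O((\kappa\theta)^n)$. The cocycle
$$
\tilde A(x)=h(\sigma x)A(x)h(x)^{-1}=\lim_nA^n((\sigma x)^*)^{-1}A^{n+1}(x^*)
$$
depends only on the non-negative coordinates.

If $x_i=y_i$ for all $i<2n$, then \eqref{eq:factors} gives
$A^n(x)^{-1}A^n(y)=\mathrm{id}+O((\kappa\theta)^n)$, and the same holds for $x^*$ and $y^*$. Hence
$h(x)-h(y)=O((\kappa\theta)^n)$. So $\tilde A$ is Lipschitz on the one-sided shift for the
parameter $\sqrt{\kappa\theta}$. It is fiber-bunched, because
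$\|\tilde A^n\|\|(\tilde A^n)^{-1}\|=O(\kappa^n)$ and $\kappa\sqrt{\kappa\theta}<1$. These estimates
hold uniformly for the $A_k$ with $k$ large, and $\tilde A_k\to\tilde A$ uniformly. So case (i)
applies. The proof of Theorem~\ref{thm:C} is complete. \qed

\section{A discontinuity point}\label{s:counter}

We prove Theorem~\ref{thm:D}. It suffices to treat $d=5$, since we may add coordinates on which all
the cocycles act as $e^{-1}$. As in the examples without fiber-bunching of Bocker and
Viana~\cite{BoV17} and Butler~\cite{But18}, a rare word triggers a perturbation that cancels the
fastest growth. Under fiber-bunching, a perturbation placed at that word cannot depend strongly
enough on remote coordinates to make the cancellation exact. We correct for a coordinate at distance
$m$ by acting at distance $m/2$. Two auxiliary directions, which are barely contracted, carry these
corrections to and from the word.

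\subsection{The cocycle}
Let $\mu$ give weight $p=1/1000$ to the symbol $1$, and let $\delta=1/50$. Define $A(x)=A_{x_0}$,
where
$$
A_0=\diag(1,e^{-1},e^{-1},e^{-\delta},e^{-\delta})+\eta(I_{21}+I_{13}),\qquad
A_1=\diag(e^{-1},1,1,1,1).
$$
For $\eta=0$ we have $\|A_i\|\|A_i^{-1}\|=e$, and so we may fix $\eta>0$ such that $A$ is
$b$-bunched. Let $a_j(i)$ be the $j$th diagonal entry of $A_i$. The two matrices are triangular in a
common ordering of the basis. Hence the two largest exponents of $A$ are
$\lambda_1=-p>\lambda_2=-\delta(1-p)$.

\subsection{The perturbation}
Let $L$ be large. We say that $x$ has a \emph{marker} at $0$ if $x_i=1$ for $-L\le i<L$ and
$x_{-L-1}=x_L=0$. Markers at other positions are defined by translation. A marker occurs at a given
position with probability $q=p^{2L}(1-p)^2$. Put $R=\lfloor1/(100q)\rfloor$ and $T=R-L$.

Suppose that $x$ has a marker at $0$. Write $y_i^-=x_{-L-1-i}$ and $y_i^+=x_{L+i}$ for $i\ge0$, and
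define
\begin{gather*}
u_m^\pm=\eta\,\one\{y_m^\pm=0\}\prod_{i<m}\frac{a_2}{a_1}(y_i^\pm),\qquad
\bar u_m^\pm=\min\{u_m^\pm,\eta e^{-(1-\delta)m}\},\\
\bar u^\pm=\sum_{m<5L}\bar u_m^\pm,\qquad
\zeta_j^\pm=a_1(y_j^\pm)\prod_{i<j}\frac{a_1}{a_4}(y_i^\pm).
\end{gather*}
Note that $\bar u^\pm_0=\eta$ and $\zeta_j^\pm\le e^{\delta j}$. To this marker we attach the
following terms:
\begin{itemize}
\item at time $0$, the matrix
$-\dfrac{e^{-2L}}{\bar u^-\bar u^+}(I_{32}+I_{34}+I_{52}+I_{54})$;
\item for each $5L\le m<T$, with $j=\lfloor m/2\rfloor$, the matrix $-\bar u_m^-\zeta_j^-I_{41}$ at
time $-L-1-j$ and the matrix $-\bar u_m^+\zeta_j^+I_{15}$ at time $L+j$.
\end{itemize}
Let $B_L(x)$ be $A(x)$ plus the sum of all the terms that the markers of $x$ place at time $0$.

\begin{lemma}
$B_L\to A$ in the Lipschitz norm.
\end{lemma}

\begin{proof}
A function that is bounded by $s$, and depends only on the coordinates $|i|\le n$, has Lipschitz
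norm at most $3se^{1.05n}$. Each of the two terms with index $m$ is bounded by $\eta e^{-0.97m}$.
Seen from the time at which it is placed, it depends only on the coordinates $|i|\le m/2+2L+1$, and
these include its marker. So the total Lipschitz norm of these terms is at most
$$
C\sum_{m\ge5L}e^{2.1L-0.445m}\le Ce^{-L/8}.
$$
For the remaining term, write $1/(\bar u^-\bar u^+)$ as a telescoping sum over the truncations of
$\bar u^\pm$ at $m=0,\dots,5L-1$. The $m$th summand is $O(e^{-0.98m})$, and it depends only on the
coordinates $|i|\le L+1+m$. So this term has Lipschitz norm at most
$$
C\sum_{m<5L}e^{-2L-0.98m+1.05(L+m)}\le Ce^{-0.6L}. \qedhere
$$
\end{proof}

\subsection{Cancellation}
Call a marker \emph{clean} if there is no other marker within distance $2R$, and
$u_m^\pm=\bar u_m^\pm$ for all $m<T$. Suppose that $x$ has a clean marker at $0$. Only its own terms
are placed in $[-R,R)$. Let $X$, $Z$ and $Y$ be the products of $B_L$ over the time intervals
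$[-R,-L)$, $[-L,L)$ and $[L,R)$.

The off-diagonal entries of the factors of $X$ are in the positions $21$, $13$, $41$, and those of
the factors of $Y$ are in the positions $21$, $13$, $15$. So $X_{11}$ and $Y_{11}$ are the products
of $a_1(x_i)$ over the corresponding intervals. Put $u^\pm=\sum_{m<T}u_m^\pm$. Since $a_2=a_3$ and
$a_4=a_5$, the definitions of $u^\pm_m$ and $\zeta^\pm_j$ give
$$
Xe_1=X_{11}\,(1,\ u^-,\ 0,\ \bar u^--u^-,\ 0),\qquad
Y^{\mathsf T}e_1=Y_{11}\,(1,\ 0,\ u^+,\ 0,\ \bar u^+-u^+).
$$
Moreover, $Z$ is $\diag(e^{-2L},1,1,1,1)$ plus the term placed at time $0$. Therefore
$$
\langle Y^{\mathsf T}e_1,ZXe_1\rangle
=X_{11}Y_{11}\Big(e^{-2L}-\frac{e^{-2L}}{\bar u^-\bar u^+}\,\bar u^-\bar u^+\Big)=0 .
$$
Let $\pi^-$ and $\pi^+$ be the orthogonal projections onto the lines of $Xe_1$ and
$Y^{\mathsf T}e_1$. We have just shown that $\pi^+Z\pi^-=0$. Also,
$\|X-\pi^-X\|\le\|\Lambda^2X\|/|Xe_1|$ and $\|Y-Y\pi^+\|\le\|\Lambda^2Y\|/|Y^{\mathsf T}e_1|$. Since
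$\|Z\|\le2$, we conclude that
\begin{equation}\label{eq:drop}
\|YZX\|\le2\|Y\|\frac{\|\Lambda^2X\|}{X_{11}}+2\|X\|\frac{\|\Lambda^2Y\|}{Y_{11}} .
\end{equation}

\subsection{Conclusion}
Condition on a marker at $0$. If, for every $m$, at most $m/100$ of the symbols
$y^-_0,\dots,y^-_{m-1}$ are equal to $1$, then $u_m^-=\bar u^-_m$ for every $m$. By the maximal
ergodic inequality, this fails with probability at most $100p=1/10$. The same holds for $y^+$. Two
markers can share only an end symbol, and so another marker occurs within distance $2R$ with
probability at most $4R\cdot2q\le8/100$. Hence the marker is clean with probability at least
$7/10$. The interval $[R,2R)$ contains at most one clean marker. So it contains one with probability
at least $7Rq/10\ge1/200$.

Fix $\vep>0$. We claim that, with probability tending to $1$ as $L\to\infty$, the product $\Pi$ of
$B_L$ over every interval $J\subset[0,3R)$ satisfies
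\begin{equation}\label{eq:typical}
\begin{gathered}
\log\|\Pi\|\le|J|\lambda_1+\vep R,\qquad
\log\|\Lambda^2\Pi\|\le|J|(\lambda_1+\lambda_2)+\vep R,\\
\sum_{i\in J}\log a_1(x_i)\ge|J|\lambda_1-\vep R .
\end{gathered}
\end{equation}
Indeed, fix $n$ such that $\frac1n\EE\log\|A^n\|$ and $\frac1n\EE\log\|\Lambda^2A^n\|$ are within
$\vep/10$ of their limits. Cut $[0,3R)$ into blocks of length $n$. The claim follows from the
uniform convergence $B_L^n\to A^n$ and the strong law of large numbers.

On the event \eqref{eq:typical} we have $\log\|B_L^{3R}\|\le3R\lambda_1+\vep R$. If, in addition,
there is a clean marker in $[R,2R)$, then \eqref{eq:drop} gives, for large $L$,
$$
\log\|B_L^{3R}\|\le R\lambda_1+T(\lambda_1+\lambda_2)+5\vep R+\log4
\le3R\lambda_1-(\lambda_1-\lambda_2)R+6\vep R .
$$
The functions $\frac1{3R}\log\|B_L^{3R}\|$ are uniformly bounded, and their means are at least
$\lambda_1(B_L,\mu)$. Since $\vep$ is arbitrary,
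$$
\limsup_{L\to\infty}\lambda_1(B_L,\mu)\le\lambda_1-\frac{\lambda_1-\lambda_2}{600}<\lambda_1(A,\mu).
$$
This proves Theorem~\ref{thm:D}. \qed

\end{document}
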